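# Uniqueness for annihilating solutions of a parabolic SPDE below the Hölder index 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mueller, Mytnik and Perkins showed that the equation $\partial_tu=\frac12\Delta u+|u|^\gamma\dot W$, driven by space–time white noise, does not determine a law when $\gamma<3/4$. We prove that for $1/2\le\gamma<3/4$ one inequality restores well-posedness. For every continuous, rapidly decreasing initial function there is exactly one law of a solution whose positive and negative parts may annihilate each other but are never created. This solution is the limit of competing populations as the competition rate tends to infinity, and of Lipschitz regularizations that keep $0$ a trap. For $\gamma=1/2$ we deduce that annihilating critical branching random walks have a scaling limit.

## 1. Introduction

We study the equation
$$\frac{\partial u}{\partial t}=\frac\Delta2u+|u|^\gamma\dot W,\qquad u(0,\cdot)=u_0,\tag{1.1}$$
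where $\dot W$ is white noise on $\mathbb R_+\times\mathbb R$. Solutions are pathwise unique for $3/4<\gamma\le1$ [Mytnik and Perkins (2011)] and for $\gamma=3/4$ [Li, Xiong and Yang (2026)]. For $\gamma<3/4$ even their law is undetermined. Mueller, Mytnik and Perkins (2014), cited below as MMP, constructed a nonzero solution with $u_0=0$, extending a result of Burdzy, Mueller and Perkins (2010) for $\gamma<1/2$.

The uniqueness theorems below $3/4$ that we know of treat either nonnegative solutions [Konno and Shiga (1988), Mytnik (1998)] or noise coefficients bounded away from zero [Han (2026)]. They do not cover solutions of (1.1) that change sign. Such solutions arise from natural models, and the counterexample of MMP leaves it unclear whether these models have limits.

**Example 1.** Particles of two signs live on $h\mathbb Z$. Each dies at rate $h^{-2}$, and at rate $h^{-2}$ puts a child of its own sign on a uniformly chosen neighboring site. A child landing among particles of the other sign is removed together with one of them. If $\xi_t(x)$ is the signed count at $x$, let $u^h_t=\frac h2\xi_t(x)$ on $[x,x+h)$. Up to the normalization of the lattice, this is Example 4 of MMP. The corresponding exponent is $\gamma=1/2$.

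**Example 2.** Two nonnegative populations, driven by independent noises and started from $u_0^+$ and $u_0^-$, compete at rate $n$:
$$\partial_tU^n=\tfrac12\Delta U^n+(U^n)^\gamma\dot W^+-nU^nV^n,\qquad \partial_tV^n=\tfrac12\Delta V^n+(V^n)^\gamma\dot W^--nU^nV^n.\tag{1.2}$$
For $\gamma=1/2$ this is the competing species model of Evans and Perkins (1994) and Mytnik (1999).

**Example 3.** In (1.1), replace $|u|^\gamma$ by Lipschitz functions $\sigma_n(u)$ that converge to it locally uniformly and satisfy $\sup_n|\sigma_n(z)|\le c_0(|z|^{1/2}+|z|)$. One choice is $\sigma_n(z)=|z|^\gamma\wedge n|z|$.

In each example, mass of opposite signs cancels and none is created. The parts $U=u^+$ and $V=u^-$ of a limit should therefore satisfy
$$\partial_tU=\tfrac12\Delta U+U^\gamma\dot W^+-\dot K,\qquad \partial_tV=\tfrac12\Delta V+V^\gamma\dot W^--\dot K,\qquad UV\equiv0,\tag{1.3}$$
for a nonnegative measure $K$. For $\gamma=1/2$ this is system (1.3) of MMP, who note that nothing was known about its uniqueness. Their nonzero solution of (1.1) is fed by immigration, so it does not decide the question:

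> Does (1.3) determine a law?

To state the answer, let $|f|_\lambda=\sup_xe^{\lambda|x|}|f(x)|$. Let $C_{\rm rap}$ be the Polish space of continuous $f$ with $|f|_\lambda<\infty$ for all $\lambda>0$, and let $C^+_{\rm rap}$ be its nonnegative cone. We write $\langle f,g\rangle=\int fg\,dx$ and $K_t(\phi)=\int_{(0,t]\times\mathbb R}\phi(x)K(ds,dx)$. Filtrations satisfy the usual hypotheses.

**Definition 1.1.** An *annihilating solution* with initial value $u_0\in C_{\rm rap}$ consists of a continuous adapted $C_{\rm rap}$-valued process $u$, an adapted nonnegative Radon measure $K$ on $(0,\infty)\times\mathbb R$, and independent $(\mathcal F_t)$-white noises $W^\pm$. We require that $U=u^+$ satisfy
$$\langle U_t,\phi\rangle=\langle u_0^+,\phi\rangle+\int_0^t\langle U_s,\tfrac12\Delta\phi\rangle\,ds+\int_0^t\!\!\int U^\gamma\phi\,dW^+-K_t(\phi),\qquad\phi\in C_c^\infty(\mathbb R),$$
and that $V=u^-$ satisfy the same identity with $u_0^-$ and $W^-$.

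An annihilating solution solves (1.1) for a suitable white noise. Conversely, any solution of (1.1) defines a distribution $\dot K=\frac12\Delta u^++(u^+)^\gamma\dot W-\partial_tu^+$, and the definition asks only that $\dot K\ge0$. This resembles the entropy inequalities of Kruzhkov (1970) for conservation laws.

**Theorem 1.2.** *Let $1/2\le\gamma<3/4$ and $u_0\in C_{\rm rap}$. There is an annihilating solution with initial value $u_0$, and the law of $(u,K)$ is unique. The process $u$ is strong Markov, and its law depends continuously on $u_0$.*

**Theorem 1.3.** *Let $u$ be the solution of Theorem 1.2.*

*(a) In Example 2, $U^n-V^n$ converges in law to $u$ in $C(\mathbb R_+,C_{\rm rap})$.*

*(b) The same is true of the solutions in Example 3.*

*(c) Let $\gamma=1/2$, and suppose in Example 1 that the deterministic initial states $u_0^h$ converge to $u_0$ in $L^1(\mathbb R)$. As $h\downarrow0$, $u^h$ converges in law to $u$ in $L^1([0,T]\times\mathbb R)$ for every $T$. The finite-dimensional distributions of the $L^1(\mathbb R)$-valued processes $u^h$ also converge.*

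Nonnegative solutions are annihilating, with $K=0$. Li and Sun (2026) showed that they are not pathwise unique for $\gamma=1/2$, so uniqueness in law cannot be strengthened in general. We do not treat $\gamma<1/2$, where our error estimates fail.

The proof compares an arbitrary annihilating solution with a fixed scheme: let the two populations evolve independently for a time $\delta$, cancel their overlap, and repeat. The expected error in one step is at most a multiple of the mass killed during it. These bounds add up to a multiple of $EK_T(1)$, which is not small. We improve on them as follows.

*Step 1.* At positive times $u$ has finitely many sign changes. We prove this by counting sign changes in a Poisson sample of $u$.

*Step 2.* Let $\gamma>1/2$. The mass that the scheme fails to kill forms two populations with the same source $K$, so only their fluctuations contribute to the error. Step 1 confines these to a few short intervals where the noise is weak, and we gain a power of $\delta$.

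*Step 3.* For $\gamma=1/2$ the equation is scale invariant and this gain is lost. Instead we show that, seen from a $K$-typical point, the average of $|u|$ at distance $r$ is much larger than $r$.

*Step 4.* For $\gamma=1/2$ the scheme has a dual process. Its error term carries a damping factor that is small at the points found in Step 3.

Several ideas are borrowed. Restoring killed mass with independent noise is the construction in Section 2 of MMP. Complex exponential duality for competing super-Brownian motions is due to Mytnik (1999). Alternating a flow with jumps drawn from harmonic measure was used by Klenke and Oeler (2010) for mutually catalytic branching. Step 1 is a stochastic analogue of Sturm's theorem [see Angenent (1988)], suggested by the classical fact that suitable Poisson samples of super-Brownian motion form a branching particle system.

Section 2 reduces the theorems to four propositions. Sections 3, 4, 5 and 6 carry out Steps 1, 3, 4 and 2, respectively. Appendix A contains the moment and tightness arguments, and Appendix B treats the particle system.

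## 2. Set-up of equations

From now on $1/2\le\gamma<3/4$. Let $p_t$ be the Gaussian kernel and $S_tf=p_t*f$. Constants $C$ may change from line to line.

A *population with coefficient $\sigma$ and killing $K$* is a continuous adapted $C^+_{\rm rap}$-valued solution of
$$\partial_tX=\tfrac12\Delta X+\sigma(X)\dot W-\dot K,\qquad K\ge0,\tag{2.1}$$
in the weak sense of Definition 1.1. We always assume that $\sigma$ is continuous and $|\sigma(a)|\le c_0(a^{1/2}+a)$. Put
$$N_t(x)=\int_0^t\!\!\int p_{t-s}(x-y)\sigma(X_s(y))W(ds,dy),\qquad k_t(x)=\int_0^t\!\!\int p_{t-s}(x-y)K(ds,dy).$$

**Lemma 2.1.** *Suppose that $E|X_0|_\lambda^p<\infty$ for all $\lambda,p$. Then, with continuous versions, $X_t=S_tX_0+N_t-k_t$. For $p\ge2$, $\lambda>0$, $t,t'\le T$ and $|x-x'|\le1$,*
$$E\sup_{t\le T}\big(|X_t|_\lambda^p+|N_t|_\lambda^p\big)+EK_T(e^{\lambda|\cdot|})^p\le C,$$
$$E|N_t(x)-N_{t'}(x')|^p\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)^pe^{-\lambda|x|}.$$
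*The constants depend only on $p,\lambda,T,c_0$ and the moments of $X_0$.*

The proof is in Appendix A. In particular, for bounded Borel $f$ and $s\le t$,
$$E\Big[\langle X_t,f\rangle+\int_s^t\!\!\int S_{t-r}f(x)K(dr,dx)\,\Big|\,\mathcal F_s\Big]=\langle X_s,S_{t-s}f\rangle.\tag{2.2}$$
The equation shows that $K_t(1)$ is continuous in $t$. Also, conditionally on the past of a finite stopping time, the shifted pair $(u,K)$ is again an annihilating solution. We call this *restarting*.

For $\sigma(a)=a^\gamma$ and $K=0$, the $C^+_{\rm rap}$-valued solution of (2.1) exists and is unique in law; see Shiga (1994), Theorems 2.5 and 2.6, and Mytnik (1998), Theorem 1.1. For $\gamma=1/2$ it is the density $w$ of super-Brownian motion. Let $\mathbb N_x$ be its canonical measure, so that $\mathbb N_x(w_t\ne0)=2/t$ and $\mathbb N_x\langle w_t,f\rangle=S_tf(x)$. For bounded Borel complex $f$ with $\operatorname{Re}f\ge0$, define
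$$\Lambda_tf(x)=\mathbb N_x\big(1-e^{-\langle w_t,f\rangle}\big).$$
Then $v_t=\Lambda_tf$ is the bounded mild solution of $\partial_tv=\frac12\Delta v-\frac12v^2$, $v_0=f$, and
$$E_ge^{-\langle w_t,f\rangle}=e^{-\langle g,\Lambda_tf\rangle},\qquad\operatorname{Re}\Lambda_tf\ge0,\qquad|\Lambda_tf|\le S_t|f|\wedge\frac4t,\tag{2.3}$$
where $g$ is the initial density. For $f\ge0$ see Perkins (2002), Sections II.5 and II.7. The complex case follows by analytic continuation.

If $\gamma=1/2$ and $f,g$ are two such complex functions, Itô's formula shows that
$$\mathcal E_r-\int_0^r\!\!\int\mathcal E_s\,(\Lambda_{t-s}f+\Lambda_{t-s}g)(x)K(ds,dx),\qquad\mathcal E_r=e^{-\langle U_r,\Lambda_{t-r}f\rangle-\langle V_r,\Lambda_{t-r}g\rangle},\tag{2.4}$$
is a martingale on $[0,t]$.

Let $\mathsf n(f)$ be the supremum of the $k$ for which there are $x_0<\dots<x_k$ with $f(x_{j-1})f(x_j)<0$ for all $j$. If $f$ is continuous and $\mathsf n(f)<\infty$, then $\mathsf n(f)$ points cut $\mathbb R$ into intervals on each of which $f$ has *constant sign*, meaning $f\ge0$ or $f\le0$.

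In the next three propositions, $(u,K)$ is any annihilating solution.

**Proposition 2.2.** *For every $t_0>0$, $\sup_{t\ge t_0}E\,\mathsf n(u_t)<\infty$, and $\sup_{t\ge t_0}\mathsf n(u_t)<\infty$ a.s.*

**Proposition 2.3.** *Let $\gamma=1/2$ and $a_\tau(t,x)=\tau^{-1/2}S_\tau|u_t|(x)$. For all $M,T>0$,*
$$\lim_{\tau\downarrow0}E\int_0^T\!\!\int\mathbf 1\{a_\tau(t,x)\le M\}K(dt,dx)=0.$$

**Proposition 2.4.** *For each $T>0$, the law of $u_T$ depends only on $u_0$.*

**Proposition 2.5.** *Let $U^n,V^n$ be populations with independent noises, a common killing $K^n$, coefficients $\sigma_n^+,\sigma_n^-$ and initial values $f_n^+,f_n^-$. Assume that $c_0$ does not depend on $n$, that $\sigma_n^\pm\to\sigma^\pm$ locally uniformly, that $f_n\to u_0$ in $C_{\rm rap}$, and that $E\int_0^T\langle U_t^n,V_t^n\rangle\,dt\to0$ for all $T$.*

*Then $U^n-V^n$ is tight in $C(\mathbb R_+,C_{\rm rap})$. For every limit point $u$, the processes $u^+,u^-$ are populations with coefficients $\sigma^+,\sigma^-$, independent noises and a common killing.*

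**Proof of Theorems 1.2 and 1.3(a),(b).** System (1.2) has $C^+_{\rm rap}$-valued solutions, also with general coefficients $\sigma^\pm$ (Appendix A). Its killing measure is $nU^nV^n\,dt\,dx$, which has expected mass at most $\|u_0\|_1$ by (2.2). Proposition 2.5 therefore gives existence, and shows that every limit point in Example 2 is an annihilating solution.

Proposition 2.4 and restarting give uniqueness of the law of $u$ and the strong Markov property, by the usual argument [Ethier and Kurtz (1986), Theorem 4.4.2]. The martingale measure of $U$ is the restriction of that of $u$ to $\{u>0\}$, so $K$ is a functional of $u$. Continuity in $u_0$ follows from Proposition 2.5. This proves Theorem 1.2 and Theorem 1.3(a).

For (b), fix $m$ and use (1.2) with coefficients $\sigma^\pm(a)=\sigma_m(\pm a)$. Its limit points solve the equation with the Lipschitz coefficient $\sigma_m$, whose solution is unique. The positive and negative parts of that solution are thus populations with a common killing. Now apply Proposition 2.5 as $m\to\infty$. ∎

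## 3. Counting sign changes: Proof of Proposition 2.2

We first bound the overlap of the smoothed populations.

**Lemma 3.1.** *$E\int_0^T\langle U_t,S_\varepsilon V_t\rangle\,dt\le C\varepsilon$ for all $\varepsilon>0$.*

**Proof.** Let $\Phi_r(t)=\langle U_t,S_rV_t\rangle=\langle S_{r/2}U_t,S_{r/2}V_t\rangle$. The two noises are independent, so the product rule gives
$$2\,\partial_rE\int_0^T\Phi_r(t)\,dt=E\Phi_r(T)-\Phi_r(0)+E\int_0^T\!\!\int S_r|u_t|(x)K(dt,dx).$$
By Lemma 2.1 the right side is bounded uniformly in $r$. Integrate over $0<r<\varepsilon$ and use $\Phi_0=\langle U,V\rangle=0$. ∎

Let $f,g\in L^1$ be nonnegative and $\lambda>0$. Take independent Poisson processes of plus points and minus points, with intensities $\lambda f$ and $\lambda g$. Let $B_\lambda(f,g)$ be the expected number of maximal runs of consecutive minus points.

Let $\ell(x)$ be the probability that the nearest point to the left of $x$ exists and is minus. Define $r(x)$ in the same way on the right. Then
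$$\ell(x)=\lambda\int_{-\infty}^xg(y)e^{-\lambda\int_y^x(f+g)}dy,\qquad B_\lambda(f,g)=\lambda\int g\,(1-\ell)\,dx.$$
These formulas extend $B_\lambda$ to a smooth function on $L^1\times L^1$, with derivatives bounded on bounded sets.

Inserting a plus point adds a run exactly when both its neighbors are minus. Inserting a minus point adds a run exactly when it has no minus neighbor. Otherwise the number of runs is unchanged. The derivatives of a Poisson expectation are the expected effects of such insertions [Last and Penrose (2018), Chapter 19]. So the first derivatives of $B_\lambda$ have kernels
$$D_fB_\lambda=\lambda\,\ell r,\qquad D_gB_\lambda=\lambda(1-\ell)(1-r).\tag{3.1}$$

Suppose that a point has been inserted at $y$ and that no sample point lies between $x$ and $y$. Then inserting a point of the same sign at $x$ has no effect. Hence the second derivatives, which are bounded by $\lambda^2$, satisfy
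$$|D_{ff}B_\lambda(x,y)+\lambda D_fB_\lambda(x)|\le\lambda^3\|f+g\|_\infty|x-y|,\tag{3.2}$$
and the same holds with $g$ in place of $f$.

Finally, $\ell'=\lambda g(1-\ell)-\lambda f\ell$ and $r'=\lambda fr-\lambda g(1-r)$. It follows that $(\ell r)'=\lambda g(r-\ell)$ and $((1-\ell)(1-r))'=\lambda f(\ell-r)$. For smooth, rapidly decreasing $f$ and $g$, integration by parts gives
$$\langle f'',D_fB_\lambda\rangle+\langle g'',D_gB_\lambda\rangle=-\lambda^2\int(f'g-g'f)(r-\ell)\,dx.\tag{3.3}$$
We write $B_\lambda(u)=B_\lambda(u^+,u^-)$.

**Lemma 3.2.** *If $\lambda(\cdot)$ is a positive deterministic $C^1$ function on $[s,t]$, then*
$$E\big[B_{\lambda(t)}(u_t)\mid\mathcal F_s\big]\le B_{\lambda(s)}(u_s)+E\Big[\int_s^t\!\!\int\big(\lambda'|u|-\tfrac12\lambda^2|u|^{2\gamma}\big)^+dx\,dv\,\Big|\,\mathcal F_s\Big].$$

**Proof.** By Lemma 2.1, $f=S_\varepsilon U$ and $g=S_\varepsilon V$ are continuous semimartingales in the Hilbert space $L^2((1+x^2)dx)\subset L^1$. Apply Itô's formula [Métivier (1982)] to $B_{\lambda(v)}(f_v,g_v)$. Since the kernels (3.1) are bounded, the stochastic integral is a martingale. We examine the other terms as $\varepsilon\downarrow0$.

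The killing term is nonpositive, by (3.1).

We have $|\partial_xS_\varepsilon U|\le C\varepsilon^{-1/2}S_{2\varepsilon}U$, and similarly for $V$. By (3.3), the Laplacian term is at most $C\varepsilon^{-1/2}\int_s^t\langle U_v,S_{3\varepsilon}V_v\rangle\,dv$ in absolute value. It tends to zero in $L^1(P)$ by Lemma 3.1.

As $\varepsilon\downarrow0$, the functions $\ell,r$ converge uniformly to those of the pair $(U,V)$. For this pair, put $q=\ell r$ on $\{u>0\}$ and $q=(1-\ell)(1-r)$ elsewhere. There is no mixed second-order term, because the noises are independent. By (3.2) and dominated convergence, the second-order terms converge to $-\frac12\iint\lambda^2q|u|^{2\gamma}$.

Since $B_\lambda(f,g)=B_1(\lambda f,\lambda g)$, the term containing $\lambda'$ converges to $\iint\lambda'q|u|$. The lemma follows because $0\le q\le1$. ∎

**Proof of Proposition 2.2.** By (3.1), $B_\lambda(u)$ increases with $\lambda$. Its limit $B_\infty(u)$ satisfies $\mathsf n(u)\le2B_\infty(u)$, since for large $\lambda$ the sample is likely to visit any given interval on which $u\neq0$.

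We may assume $t_0\le1/2$. Take $\lambda(v)=(t_0-v)^{-4}$ for $v<t_0$, so that $\lambda\ge16$ and $\lambda'=4\lambda^{5/4}$. If $a>0$ and $\lambda'a>\frac12\lambda^2a^{2\gamma}$, then $a^{2\gamma-1}<8\lambda^{-3/4}\le1$. This is impossible for $\gamma=1/2$, and for $1/2<\gamma<3/4$ it forces $a<64\lambda^{-3/2}$. In either case
$$\big(\lambda'a-\tfrac12\lambda^2a^{2\gamma}\big)^+\le C\lambda'\lambda^{-9/8}a^{1/4}.$$
Now $\int_0^{t_0}\lambda'\lambda^{-9/8}dv<\infty$, and $E\int|u_v|^{1/4}dx$ is bounded by Lemma 2.1. Lemma 3.2 gives $\sup_{v<t_0}EB_{\lambda(v)}(u_v)<\infty$. By monotonicity in $\lambda$ and Fatou's lemma, $EB_\infty(u_{t_0})<\infty$.

For constant $\lambda$, Lemma 3.2 says that $B_\lambda(u_t)$ is a continuous nonnegative supermartingale. For $t\ge t_0$, therefore,
$$EB_\lambda(u_t)\le EB_\infty(u_{t_0}),\qquad P\Big(\sup_{t\ge t_0}B_\lambda(u_t)>m\Big)\le\frac{EB_\infty(u_{t_0})}m.$$
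Let $\lambda\to\infty$. ∎

## 4. The density near the killing sites: Proof of Proposition 2.3

In this section $\gamma=1/2$. Fix $M\ge1$ and an interval $I=[\alpha,\beta]$ of length $l>0$. Write $\kappa(s,t]=K((s,t]\times I)$.

Let $\mathcal A_\tau$ be the closed set of $f\in C_{\rm rap}$ with $\|f\|_1\le M$ for which some $z\in I$ has the following properties:

- $f$ has constant sign on $[\alpha-2l,z]$, and constant sign on $[z,\beta+2l]$;
- $(2\tau)^{-1/2}S_{2\tau}|f|(z)\le M$.

From such a state there is a definite chance that the killing in $I$ nearly stops.

**Lemma 4.1.** *For each $\varepsilon>0$ there are $c,L,\tau_0>0$ such that, whenever $\tau\le\tau_0$ and $u_0\in\mathcal A_\tau$,*
$$P\big(\kappa(0,\tau]\le L\tau,\ \kappa(\tau/2,\tau]\le\varepsilon\tau\big)\ge c.$$

**Proof.** Choose $X^+\in\{U,V\}$ with $X_0^+=0$ on $[z,\beta+2l]$, and $X^-\in\{U,V\}$ with $X_0^-=0$ on $[\alpha-2l,z]$. The two choices may coincide. Put $J_+=[z,\beta+l]$, $J_-=[\alpha-l,z]$ and
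$$Z_s=\sum_\pm\langle X_s^\pm,S_{\tau-s}\mathbf 1_{J_\pm}\rangle.$$
For small $\tau$ and $r\le\tau$ we have $S_r\mathbf 1_{J_\pm}\ge1/3$ on $I\cap J_\pm$. So (2.2) gives
$$E\big[\kappa(s,\tau]\mid\mathcal F_s\big]\le3Z_s.\tag{4.1}$$
If $X_0^\pm(y)>0$, the Gaussian tail bound gives $(S_\tau\mathbf 1_{J_\pm}(y))^{1/2}\le e^{-(y-z)^2/4\tau}+e^{-l^2/4\tau}$. Since $u_0\in\mathcal A_\tau$, for small $\tau$ we get
$$Z_0\le\sum_\pm\big\langle X_0^\pm,(S_\tau\mathbf 1_{J_\pm})^{1/2}\big\rangle\le CM\tau.\tag{4.2}$$

For nonnegative $f$ and $g$, the process $\mathcal E$ in (2.4) is a submartingale. Apply this at time $\tau/2$, with terminal value $\exp(-\mu Z_{\tau/2}/\tau)$, where $\mu>0$. By (2.3) and the inequality $x\wedge8\le3\sqrt x$,
$$Ee^{-\mu Z_{\tau/2}/\tau}\ge\exp\Big(-\tau^{-1}\sum_\pm\big\langle X_0^\pm,(\mu S_\tau\mathbf 1_{J_\pm})\wedge8\big\rangle\Big)\ge e^{-CM\sqrt\mu}.$$
Fix $\mu$ so large that $4c:=e^{-CM\sqrt\mu}-e^{-\mu\varepsilon/6}>0$. Then $P(Z_{\tau/2}\le\varepsilon\tau/6)\ge4c$.

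By (4.1) and the conditional Markov inequality, $P(\kappa(\tau/2,\tau]\le\varepsilon\tau)\ge2c$. By (4.1) and (4.2), we can choose $L$ with $P(\kappa(0,\tau]>L\tau)\le c$. ∎

**Proof of Proposition 2.3.** We first show that
$$\lim_{\tau\downarrow0}E\int_0^T\mathbf 1\{u_t\in\mathcal A_\tau\}\,\kappa(dt)=0.\tag{4.3}$$
Let $\nu_t=\liminf_nn\,\kappa(t-1/n,t]$, a predictable process. The function $t\mapsto\kappa(0,t]$ is continuous and nondecreasing. By de la Vallée Poussin's theorem [Saks (1937), Chapter IV], it has a derivative in $[0,\infty]$ at $\kappa$-a.e. $t$, necessarily equal to $\nu_t$. Moreover,
$$\kappa\{t\le T:\nu_t\le4\varepsilon\}\le4\varepsilon T.\tag{4.4}$$

Fix $\varepsilon>0$, take $c$ and $L$ from Lemma 4.1, and let
$$F_\tau(t)=\{\kappa(t,t+\tau]\le L\tau,\ \kappa(t+\tau/2,t+\tau]\le\varepsilon\tau\}.$$
At a time where the derivative exists and exceeds $4\varepsilon$, the event $F_\tau(t)$ fails for all small $\tau$. The first inequality fails if $\nu_t=\infty$, and the second fails otherwise.

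Write integrals against $\kappa(dt)$ as Lebesgue integrals along the stopping times $\inf\{t:\kappa(0,t]>r\}$, $r\ge0$, and restart at these times. Lemma 4.1 gives
$$c\,E\int_0^T\mathbf 1\{u_t\in\mathcal A_\tau,\ \nu_t>4\varepsilon\}\,\kappa(dt)\le E\int_0^T\mathbf 1_{F_\tau(t)}\mathbf 1\{\nu_t>4\varepsilon\}\,\kappa(dt).$$
The right side tends to zero by dominated convergence. Together with (4.4), this proves (4.3).

By Proposition 2.2, almost surely every $(t,x)$ with $t>0$ has the following property. There are an integer $M$ and an interval $I\ni x$ with rational endpoints such that $\|u_t\|_1\le M$ and the sign condition above holds with $z=x$.

Finitely many pairs $(I,M)$ therefore account for all but an arbitrarily small part of the finite measure $P(d\omega)K(dt,dx)$ on $\{t\le T\}$. We may increase each $M$ beyond the constant in the proposition. On the part belonging to $(I,M)$, the inequality $a_{2\tau}(t,x)\le M$ implies $u_t\in\mathcal A_\tau$. The result now follows from (4.3). ∎

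## 5. A dual process: Proof of Proposition 2.4 for $\gamma=1/2$

Fix $T>0$ and a real $\phi\in C_c(\mathbb R)$, and let $b=\|\phi\|_\infty$. For real $f\in L^1$ and bounded complex $\psi$ with $\operatorname{Re}\psi\ge0$, put
$$H(f,\psi)=e^{-\langle f^+,\psi\rangle-\langle f^-,\bar\psi\rangle}=e^{-\langle|f|,\operatorname{Re}\psi\rangle-i\langle f,\operatorname{Im}\psi\rangle}.$$

Cut $[-n,n)$ into intervals $I_j$ of length $1/n$. Let $\Pi=\Pi_n$ replace a function by its average on each $I_j$, and by zero elsewhere. Let $\vartheta$ be uniform on $(0,1)$ and let $\xi_{k,j}$ be standard Cauchy variables. These are independent of each other and of $(u,K)$.

Given $\delta>0$, set $r_0=0$ and $r_k=(k-1+\vartheta)\delta$ for $k\ge1$. Define the dual process by $\psi_0=i\phi$ and
$$\psi_r=\Lambda_{r-r_k}\psi_{r_k}\quad(r_k\le r<r_{k+1}),\qquad\psi_{r_k}=i\,\Pi\operatorname{Im}\psi_{r_k-}+i\sum_j\xi_{k,j}\mathbf 1_{I_j}\,\Pi\operatorname{Re}\psi_{r_k-}.$$
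The characteristic function of the Cauchy law gives
$$E\big[H(f,\psi_{r_k})\mid\psi_{r_k-}\big]=H(\Pi f,\psi_{r_k-}).\tag{5.1}$$

Write $R_r=\operatorname{Re}\psi_r$. In the next two lemmas $\vartheta$ is fixed. Let $\chi_0=i\phi$, let $\chi$ evolve by $\Lambda$ between the times $r_k$, and let $\chi_{r_k}=\Pi\chi_{r_k-}$. Then $\chi$ is deterministic, $\operatorname{Re}\chi\ge0$ and $|\chi|\le b$.

**Lemma 5.1.** *(a) $Ee^{-\langle g,\psi_r\rangle}=e^{-\langle g,\chi_r\rangle}$ for nonnegative $g\in L^1$. This also holds at $r=r_k-$.*

*(b) $E\psi_r=\chi_r$ for $r_k<r<r_{k+1}$. In particular, $ER_r\le b$.*

*(c) If $\psi_{r_k}=iY$, then $E(1-\cos\langle f,Y\rangle)\le2b\|f\|_1$ for real $f\in L^1$.*

*(d) $E|H(f,\psi_{r_k-})-H(f',\psi_{r_k-})|\le3(b\|f-f'\|_1)^{1/2}$ for real $f,f'\in L^1$.*

**Proof.** Suppose that (a) holds at $r_k$. Insert an independent super-Brownian density for $g$ and average, first under $P_g$ and then under $\mathbb N_x$. This gives (a) on $(r_k,r_{k+1})$ and at $r_{k+1}-$, and it gives (b). Since $\Pi g\ge0$, formula (5.1) gives (a) at $r_{k+1}$.

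By (a), $1-\operatorname{Re}Ee^{-\langle g,\psi\rangle}\le b\|g\|_1$ for $g\ge0$. Part (c) follows from this and the inequality $1-\cos(x-y)\le2(1-\cos x)+2(1-\cos y)$.

The same bound gives $E|1-e^{-\langle g,\psi\rangle}|^2\le2b\|g\|_1$. The difference in (d) is at most the sum of $|1-e^{-\langle g,\psi\rangle}|$ over the positive and negative parts $g$ of $f^+-f'^+$ and $f^--f'^-$. The norms of these four functions add up to $\|f-f'\|_1$, which proves (d). ∎

The next lemma provides the damping described in Step 4.

**Lemma 5.2.** *For each $\eta>0$ there are $\theta\in(0,1/2)$ and $M,\delta_0>0$, depending only on $\eta$ and $b$, with the following property. If $\delta\le\delta_0$, $r=r_k+\tau\in(r_k,r_{k+1})$, $0\le f\in L^1$ and $x\in\mathbb R$, then*
$$E\big[R_r(x)e^{-\langle f,R_r\rangle}\big]\le\eta+b\,\mathbf 1\big\{(\theta\tau/2)^{-1/2}S_{\theta\tau/2}f(x)\le M\big\}.$$

**Proof.** Put $s=\theta\tau$, $R'=R_{r-s}$ and $a=(s/2)^{-1/2}S_{s/2}f(x)$. By Lemma 5.1(b), we need only consider $a>M$.

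At time $r_k+v$ we have $0\le R\le4/v$ by (2.3), and
$$\partial_vR=\tfrac12\Delta R-\tfrac12R^2+\tfrac12(\operatorname{Im}\psi)^2.$$
Hence $v^2R_{r_k+v}$ is a supersolution of the heat equation, and
$$\rho:=R_r-(1-\theta)^2S_sR'\ge0.\tag{5.2}$$
Lemma 5.1(b) and the mild equation for $\chi$ give $E\rho(x)\le2\theta b+\delta b^2$.

Let $L\ge1$ and $J=[x-L\sqrt s,x+L\sqrt s]$. Then
$$R_r(x)\le\rho(x)+S_s(\mathbf 1_{J^c}R')(x)+s^{-1/2}\int_JR'\,dy.\tag{5.3}$$
The middle term has mean at most $b/L^2$.

For $y\in J$ and all $z$ we have $p_s(y-z)\ge2^{-1/2}e^{-L^2}p_{s/2}(x-z)$. So (5.2) gives
$$\langle f,R_r\rangle\ge\tfrac14\langle S_sf,R'\rangle\ge\langle g,R'\rangle,\qquad g=A\sqrt s\,\mathbf 1_J,\quad A=\tfrac18e^{-L^2}a.$$
Since $ye^{-y}\le1-e^{-y}$, the last term of (5.3) contributes at most
$$(As)^{-1}E\big(1-e^{-\langle g,R'\rangle}\big).\tag{5.4}$$

Let $w,w'$ be independent super-Brownian densities at time $\tau-s$, both started from $g/2$ and independent of $\psi_{r_k}=iY$. By (2.3), $e^{-\langle g,R'\rangle}=E[e^{-i\langle w-w',Y\rangle}\mid Y]$. Lemma 5.1(c) then gives
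$$E\big(1-e^{-\langle g,R'\rangle}\big)\le2b\,E\|w-w'\|_1.$$
The mild equation for $w$, with $p_t^2\le(2\pi t)^{-1/2}p_t$, shows that $\operatorname{Var}w(y)\le\frac12\sqrt\tau\,S_{\tau-s}g(y)$. Therefore
$$E\|w-w'\|_1\le\int\big(\sqrt\tau\,S_{\tau-s}g\big)^{1/2}dy\le C_L\sqrt A\,\tau.$$

Combining these bounds, the expectation in the lemma is at most
$$2\theta b+\delta b^2+bL^{-2}+C_L\,b\,\theta^{-1}a^{-1/2}.$$
Choose $\theta$, $\delta_0$, $L$ and $M$, in that order. ∎

**Proof of Proposition 2.4 for $\gamma=1/2$.** Condition on the dual process and follow $H(u_t,\psi_{T-t})$ for $0\le t\le T$. Between the times $T-r_k$, apply (2.4) with the pair $(\psi,\bar\psi)$. The drift is $2HR_{T-t}(x)K(dt,dx)$, and $|H|=e^{-\langle|u_t|,R_{T-t}\rangle}$. At the times $T-r_k$, apply (5.1) and Lemma 5.1(d). We obtain
$$\begin{aligned}\big|Ee^{-i\langle u_T,\phi\rangle}-EH(u_0,\psi_T)\big|\le{}&2E\int_0^T\!\!\int R_{T-t}(x)e^{-\langle|u_t|,R_{T-t}\rangle}K(dt,dx)\\&+3\sqrt b\,(T/\delta+1)\,E\sup_{t\le T}\|u_t-\Pi_nu_t\|_1^{1/2}.\end{aligned}$$
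For fixed $\delta$ the last term tends to zero as $n\to\infty$, because $\{u_t:t\le T\}$ is compact in $L^1$.

If $t\le T-\delta$, the time from the last $r_k$ to $T-t$ is uniform on $(0,\delta)$. By Lemmas 5.1(b) and 5.2, the first term is at most
$$2\eta\,EK_T(1)+2b\,EK\big((T-\delta,T]\times\mathbb R\big)+\frac{2b}\delta\int_0^\delta E\int_0^T\!\!\int\mathbf 1\{a_{\theta\tau/2}(t,x)\le M\}K(dt,dx)\,d\tau,$$
uniformly in $n$. Let $\delta\downarrow0$, using Proposition 2.3, and then let $\eta\downarrow0$. This proves
$$\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\big|Ee^{-i\langle u_T,\phi\rangle}-EH(u_0,\psi_T)\big|=0.$$
The law of $\psi$ does not depend on the solution. So the characteristic functional of $u_T$ is determined by $u_0$. ∎

## 6. Restoring the killed mass: Proof of Proposition 2.4 for $\gamma>1/2$

For $f\in C_{\rm rap}$, let $X,X'$ be independent populations with coefficient $a^\gamma$ and no killing, started from $f^+$ and $f^-$. Define $Q_\delta G(f)=EG(X_\delta-X'_\delta)$. Let $\mathcal L$ be the set of bounded functions on $C_{\rm rap}$ with $|G(f)-G(f')|\le\|f-f'\|_1$.

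**Lemma 6.1.** *$Q_\delta\mathcal L\subset\mathcal L$.*

**Proof.** Take $g,g'\in C^+_{\rm rap}$. Solve the equation with coefficient $a^\gamma\wedge ma$ from $g$, $g'$, $g\wedge g'$ and $g\vee g'$, using one noise. By the comparison theorem [Shiga (1994), Corollary 2.4], the first two solutions lie between the last two. Expected mass is conserved, so the expected $L^1$ distance between the first two is at most $\|g-g'\|_1$.

By Lemma 2.1, uniqueness in law and Fatou's lemma, a weak limit as $m\to\infty$ is a coupling with the same bound for the coefficient $a^\gamma$. Apply this independently to $(f^+,f'^+)$ and $(f^-,f'^-)$. ∎

Consider the solution on an interval $[t,t+\delta]$. In the next two lemmas we shift this interval to $[0,\delta]$, so that $u_0$ denotes the random state at time $t$. Let $k$ be the potential of the shifted killing measure, as in Lemma 2.1, and put
$$\Gamma(a,b)=\big((a+b)^{2\gamma}-a^{2\gamma}\big)^{1/2},\qquad a,b\ge0.$$

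**Lemma 6.2.** *On some filtered space there are a copy of $(u,K,W^\pm)$, two further independent white noises $\widetilde W^\pm$, and continuous adapted $C^+_{\rm rap}$-valued processes $\widetilde U,\widetilde V$ such that*
$$\widetilde U_s(x)=k_s(x)+\int_0^s\!\!\int p_{s-v}(x-y)\,\Gamma(U,\widetilde U)(v,y)\,\widetilde W^+(dv,dy),\tag{6.1}$$
*and $\widetilde V$ satisfies the same equation with $V$ and $\widetilde W^-$.*

*Given $u_0$, the processes $\bar U=U+\widetilde U$ and $\bar V=V+\widetilde V$ are independent populations with coefficient $a^\gamma$ and no killing.*

**Proof.** For $m\geq1$ let
$$\Gamma_m(a,b)=\inf_{c\ge0}\{\Gamma(a,c)+m|b-c|\},\qquad k_s^m=m\int_{s-1/m}^sS_{1/m}k_v\,dv,$$
with $k_v=0$ for $v<0$. The functions $\Gamma_m$ are Lipschitz in $b$, vanish at $b=0$, and increase to $\Gamma$ locally uniformly. The function $k^m$ solves the heat equation with a continuous, adapted, nonnegative source, and $k^m\to k$ in $C([0,\delta],C_{\rm rap})$.

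Stop when $K(1)$ becomes large, so that this source is bounded. Theorems 2.2 and 2.3 of Shiga (1994), on equations with random Lipschitz coefficients, then give a unique nonnegative solution of (6.1) with $k^m,\Gamma_m$ in place of $k,\Gamma$. Do the same for $\widetilde V$.

Since $\Gamma_m(a,b)\le(a+b)^\gamma$, the proof of Lemma 2.1 gives moment and increment bounds that are uniform in $m$. These solutions are therefore tight, jointly with $(u,K)$ and the four noises. Any weak limit satisfies (6.1).

In the equations for $\bar U$ and $\bar V$ the killing cancels. Their martingale measures are orthogonal, with intensities $\bar U^{2\gamma}$ and $\bar V^{2\gamma}$. Given $u_0$, each of the two martingale problems has a unique solution, which is therefore extremal.

By the Jacod–Yor theorem [Jacod (1979), Chapter XI], every bounded functional of $\bar U$ equals its conditional mean plus an element of the stable subspace generated by the martingales of $\bar U$. The same holds for $\bar V$. Orthogonality now gives conditional independence. (MMP, Remark A.2, indicate another proof, by duality.) ∎

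Write $O(\delta^\infty)$ for a quantity bounded by $C_p\delta^p$ for every $p$.

**Lemma 6.3.** *Let $\eta=(2\gamma-1)/16$, and let $\bar\kappa$ be the expected mass killed in the interval. Then $E\|\widetilde U_\delta-\widetilde V_\delta\|_1\le2\bar\kappa$. Moreover, uniformly over intervals contained in $[t_0,T]$, where $t_0>0$,*
$$E\|\widetilde U_\delta-\widetilde V_\delta\|_1\le C(\delta^{1+\eta}\bar\kappa)^{1/2}+O(\delta^\infty).$$

**Proof.** By (6.1) and Lemma 2.1,
$$E[\widetilde U_s\mid u_0]=E[\widetilde V_s\mid u_0]=E[k_s\mid u_0]\le S_sU_0\wedge S_sV_0,\qquad E\|\widetilde U_s\|_1\le\bar\kappa.\tag{6.2}$$
This gives the first bound.

Put $d=\delta^{1/2-\eta}$. Let $D$ be the set of $y$ such that $u_0$ takes both signs on $[y-d,y+d]$. Then $|D|\le2d\,\mathsf n(u_0)$, so $E|D|\le Cd$ by Proposition 2.2. For $y\notin D$, one of $U_0,V_0$ vanishes on $[y-d,y+d]$. By (6.2) and the Gaussian tail bound,
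$$E\int_{D^c}(\widetilde U_s+\widetilde V_s)\,dy=O(\delta^\infty),\qquad s\le\delta.\tag{6.3}$$

By Lemma 2.1 and Kolmogorov's criterion, the Hölder-$\frac13$ constant $\mathsf H$ of $u_0$ has all moments, uniformly in $t\in[t_0,T]$. A point $y\in D$ lies within distance $d$ of a zero of $u_0$. Hence
$$S_sU_0(y)\le C\mathsf Hd^{1/3}\le C\mathsf H\delta^{5/32}.$$
Also, $\bar U_s(y)-S_sU_0(y)$ has $p$th moment $O(\delta^{p/4})$. It follows that
$$\sup_{s\le\delta,\,y}P\big(y\in D,\ \bar U_s(y)>\delta^{1/8}\big)=O(\delta^\infty).\tag{6.4}$$

The mean value theorem gives $\Gamma(U,\widetilde U)^2\le2\bar U^{2\gamma-1}\widetilde U$. Therefore
$$\Gamma(U,\widetilde U)^2\le2\delta^{2\eta}\widetilde U+2\cdot\mathbf 1_D\,\bar U^{2\gamma}\mathbf 1\{\bar U>\delta^{1/8}\}+2\cdot\mathbf 1_{D^c}\,\bar U^{2\gamma-1/2}\widetilde U^{1/2}.$$
Apply the Cauchy–Schwarz inequality to the last two terms, using (6.4), (6.3) and Lemma 2.1 for $\bar U$. This gives
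$$E\int\Gamma(U_s,\widetilde U_s)^2\,dy\le2\delta^{2\eta}\bar\kappa+O(\delta^\infty),$$
and the same bound holds for $V$.

The potential $k$ cancels in $\widetilde U-\widetilde V$. Since $\|p_v\|_2^2=(4\pi v)^{-1/2}$, the Itô isometry gives
$$E\|\widetilde U_\delta-\widetilde V_\delta\|_2^2\le C\delta^{1/2+2\eta}\bar\kappa+O(\delta^\infty).$$
Finally,
$$E\int_D|\widetilde U_\delta-\widetilde V_\delta|\,dy\le\big(E|D|\cdot E\|\widetilde U_\delta-\widetilde V_\delta\|_2^2\big)^{1/2},$$
and (6.3) controls the integral over $D^c$. ∎

**Proof of Proposition 2.4 for $\gamma>1/2$.** We return to the original time variable. Let $G\in\mathcal L$, $\delta=T/n$ and $G_j=Q_\delta^{n-j-1}G$. Then
$$EG(u_T)-Q_\delta^nG(u_0)=\sum_{j=0}^{n-1}E\big[G_j(u_{(j+1)\delta})-Q_\delta G_j(u_{j\delta})\big].$$
We have $G_j\in\mathcal L$ by Lemma 6.1, and $\bar U-\bar V=u+\widetilde U-\widetilde V$. By Lemma 6.2, the $j$th term is bounded in absolute value by $E\|\widetilde U_\delta-\widetilde V_\delta\|_1$ for the $j$th interval.

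Use the first bound of Lemma 6.3 when $j\delta<t_0$, and the second otherwise. The Cauchy–Schwarz inequality gives
$$|EG(u_T)-Q_\delta^nG(u_0)|\le2EK_{t_0+\delta}(1)+C\big(T\delta^\eta EK_T(1)\big)^{1/2}+O(\delta^\infty).$$
Let $n\to\infty$ and then $t_0\downarrow0$. We find that $EG(u_T)=\lim_nQ_{T/n}^nG(u_0)$. The class $\mathcal L$ determines laws, so the proof is complete. ∎

## Appendix A: Moment bounds, tightness and proof of Proposition 2.5

**Proof of Lemma 2.1.** We follow Mueller and Perkins (1992), Section 4; see also MMP, Appendix A. Testing (2.1) with the heat kernel gives $X_t=S_tX_0+N_t-k_t$, and hence $0\le X_t\le S_tX_0+N_t$.

Put $m_p(t)=\sup_{s\le t,\,x}e^{\lambda|x|}EX_s(x)^p$. Localization and Fatou's lemma give $EX_t\le S_tEX_0$, so $m_1(T)\le C$. The Burkholder–Davis–Gundy and Jensen inequalities, with $|\sigma(a)|^{2p}\le C(a^p+a^{2p})$, give
$$m_{2p}(t)\le C+C\int_0^t(t-s)^{-1/2}\big(m_p(s)+m_{2p}(s)\big)\,ds.$$
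Here we first stop when $|X_t|_\lambda$ becomes large, so that all terms are finite. Gronwall's lemma and induction over powers of two bound every $m_p(T)$.

The increment bound now follows from the heat kernel estimate
$$\int_0^t\!\!\int\big(p_{t-s}(x-y)-p_{t'-s}(x'-y)\big)^2e^{-\lambda|y|}\,dy\,ds\le C\big(|t-t'|^{1/2}+|x-x'|\big)e^{-\lambda|x|}$$
for $t'\le t\le T$ and $|x-x'|\le1$, with $p_v=0$ for $v<0$ [Mueller and Perkins (1992), Lemma 4.3]. Kolmogorov's criterion on unit spatial intervals gives the bounds on suprema. Testing (2.1) with cutoffs of $\cosh\lambda x$ gives the bound on $K$. ∎

These bounds do not depend on the killing. They also yield solutions of (1.2), with general coefficients $\sigma^\pm$. Truncate the product $U^nV^n$ and approximate $\sigma^\pm$ by Lipschitz functions vanishing at zero. The resulting solutions are nonnegative by Theorem 2.3 of Shiga (1994), and tight by Lemma 2.1. Their limit points solve (1.2).

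**Proof of Proposition 2.5.** The killing cancels in $u^n=U^n-V^n$, so $u^n$ is $S_tf_n$ plus a difference of two stochastic convolutions. Lemma 2.1 and Kolmogorov's criterion show that $u^n$ is tight in $C(\mathbb R_+,C_{\rm rap})$. They also show that the martingale terms $M^{n,\pm}(\phi)$ of the two populations are tight. The measures $K^n$ are vaguely tight on $[0,\infty)\times\mathbb R$.

Take a subsequence along which all these objects converge jointly, for $\phi$ in a countable dense family. We have
$$U^n-(u^n)^+=V^n-(u^n)^-=U^n\wedge V^n\le(U^nV^n)^{1/2}.$$
So $U^n$ and $V^n$ converge to $u^+$ and $u^-$ in $L^2([0,T]\times\mathbb R)$, in law and jointly with the rest. By the moment bounds, the limits $M^\pm(\phi)$ are orthogonal continuous martingales with brackets $\int_0^t\langle\sigma^\pm(u_s^\pm)^2,\phi^2\rangle\,ds$.

The two limiting equations hold for almost every $t$, and then for every $t$ by right continuity. Letting $t\downarrow0$ shows that $K$ has no mass at time zero. On an enlarged space, $M^+$ and $M^-$ can be represented by independent white noises. ∎

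## Appendix B: The particle system and proof of Theorem 1.3(c)

Each particle has mass $h^2/2$. Let $U^h=(u^h)^+$ and $V^h=(u^h)^-$. Let $\Delta_h$ be the lattice Laplacian, and $S^h$ the semigroup of $\Delta_h/2$. Regard a birth onto a site of the other sign as a birth followed by an annihilation. At each annihilation, let $K^h$ spread mass $h^2/2$ uniformly over the cell concerned. For $\phi\in C_c^\infty$,
$$\langle U_t^h,\phi\rangle=\langle U_0^h,\phi\rangle+\int_0^t\langle U_s^h,\tfrac12\Delta_h\phi\rangle\,ds+M_t^{h,+}(\phi)-K_t^h(\phi),\tag{B.1}$$
and similarly for $V^h$.

The martingales $M^{h,\pm}(\phi)$ have jumps of size $O(h^2)$ and no common jumps. Their predictable brackets are $\int_0^t\langle(u_s^h)^\pm,\phi^2+O(h)\rangle\,ds$. Taking $\phi=1$ shows that $\sup_{t\le T}\|u_t^h\|_1$ and $K_T^h(1)$ are bounded in $L^2(P)$. Dropping $K^h$ gives
$$E|u_t^h|\le S_t^h|u_0^h|.\tag{B.2}$$

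*Tightness.* Let $N_t^h=u_t^h-S_t^hu_0^h$. For $|k|\le\pi/h$, its lattice Fourier transform is
$$\widehat N_t^h(k)=\int_0^te^{-\lambda_h(k)(t-s)}\,dM_s^{h,k},\qquad\lambda_h(k)=\frac{1-\cos kh}{h^2}\ge\frac{2k^2}{\pi^2}.$$
Here $M^{h,k}$ is a complex martingale with bracket $\int_0^t\|u_s^h\|_1\,ds$. Hence, for $t,t'\le T$,
$$E|\widehat N_t^h(k)-\widehat N_{t'}^h(k)|^2\le C(|t-t'|\wedge k^{-2}),\qquad \widehat N^h_0=0.$$
Plancherel's identity gives $E\|N_t^h\|_2^2\le C$ and
$$E\|N_t^h-N_{t'}^h\|_2^2\le C|t-t'|^{1/2},\qquad E\|N_t^h(\cdot+y)-N_t^h\|_2^2\le C|y|.$$
The last bound holds first for $y\in h\mathbb Z$, and then for all $y$ because $N^h_t$ is a step function.

Thus $N^h$ is bounded in mean square in the Sobolev space $H^{1/8}([0,T]\times\mathbb R)$, and each $N_t^h$ is bounded in mean square in $H^{1/8}(\mathbb R)$. Also $S_t^hu_0^h\to S_tu_0$ in $L^1$, uniformly for $t\le T$, and (B.2) controls the spatial tails. By Rellich's theorem, $u^h$ is tight in $L^1([0,T]\times\mathbb R)$, and each $u_t^h$ is tight in $L^1(\mathbb R)$.

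The measures $K^h$ are vaguely tight. The martingales $M^{h,\pm}(\phi)$ are tight with continuous limits, by the bounds on their brackets and jumps.

*Identification of the limit.* Take a joint limit point of these objects, for finitely many times $t_1,\dots,t_m$ and a countable dense family of $\phi$. The convergence of $u^h$ is strong in $L^1$, so $U^h$ and $V^h$ converge to $u^+$ and $u^-$.

The approximating martingales have bounded fourth moments. Their limits $M^\pm(\phi)$ are therefore orthogonal continuous martingales with brackets $\int_0^t\langle u_s^\pm,\phi^2\rangle\,ds$. Letting $h\downarrow0$ in (B.1) gives the equations of Definition 1.1 for almost every $t$.

Subtracting these equations gives $u_t=S_tu_0+N_t$ almost everywhere, where $N$ is a stochastic convolution with coefficient $|u|^{1/2}$. By (B.2), $E|u_t|\le S_t|u_0|$ almost everywhere. Moreover, for $p\ge1$,
$$E|N_t(x)|^{2p}\le C\int_0^t\!\!\int p_{t-s}(x-y)^2\,E|u_s(y)|^p\,dy\,ds.$$
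Induction over powers of two gives all the weighted moment bounds of Appendix A. So $u$ has a continuous $C_{\rm rap}$-valued version, and this version satisfies the equations for every $t$.

The killing cancels in the equation for $\langle u_t^h,\phi\rangle$, so these processes converge locally uniformly in $t$. This identifies the limit of $u_{t_j}^h$ with $u_{t_j}$.

Every limit point is thus an annihilating solution with initial value $u_0$. Theorem 1.2 completes the proof. ∎
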